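\documentclass[leqno,a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{\textsc{Theorem}}[section]
\newtheorem{prop}[thm]{\textsc{Proposition}}
\newtheorem{lem}[thm]{\textsc{Lemma}}
\newtheorem{defn}[thm]{\textsc{Definition}}
\renewcommand{\proofname}{\textsc{Proof}}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{$\mathrm{(\roman{enumi})}$}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\lin}{\operatorname{lin}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\title{The roots of the $b$-functions for nilpotent cones\\
of types $A$, $B$ and $C$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
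\maketitle

\begin{abstract}
We determine all roots of the $b$-function (Bernstein--Sato polynomial) of
the nilpotent cone of $\mathfrak{gl}_n$, $\mathfrak{so}_{2n+1}$ and
$\mathfrak{sp}_{2n}$, for every $n$. The proof uses Dunkl operators and the
equivariant cohomology of spanning line configurations. We also prove that
the non-integral roots are simple and that the integral roots are at most
double.
\end{abstract}

\section{Introduction}

This paper concerns the $b$-function of the nilpotent cone of a reductive Lie
algebra. Budur, Musta\c{t}\u{a} and Saito \cite{BMS} defined the $b$-function
of an arbitrary ideal. In codimension greater than one its roots are known for
few families. The main ones are monomial ideals \cite{BMS2}, and maximal
minors and sub-maximal Pfaffians (L\H{o}rincz, Raicu, Walther and Weyman
\cite{LRWW}). For the nilpotent cone the largest root is given by
\cite[Theorem 4]{BMS}, and a few more roots come from the simple surface
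singularity along the subregular orbit. The recent formulas for minimal
exponents of complete intersections \cite{CDM, Lee} concern a single root and
need smoothness or non-degeneracy hypotheses. Laurent \cite{Laurent} studied a
different invariant, the $b$-functions of the Harish-Chandra system along
nilpotent orbits. As far as we know, the set of roots for the nilpotent cone
has not been determined for any infinite series of Lie algebras.

Let $\g$ be $\mathfrak{gl}_n$, $\mathfrak{so}_{2n+1}$ or $\mathfrak{sp}_{2n}$
over $\C$, and let $G$ be its adjoint group. We set $m=1$ in the first case
and $m=2$ in the other two, so that the basic invariants have degrees
$m,2m,\dots,nm$. By Kostant \cite{Kostant} they generate the ideal of the
nilpotent cone. We denote the $b$-function of this ideal by $b(s)$, and the
number of positive roots of $\g$ by $N$. Thus $n+N=m\binom{n+1}{2}$.

For a positive integer $k$ and $j\in\Z$ we set
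\[
\rho_k(j)=\frac1k\left(\binom{n+1}{2}+\binom k2+\frac jm\right),
\qquad
a_k=\sum_{i=1}^n\left\lfloor\frac{mi-1}{mk-1}\right\rfloor\quad(mk>1).
\]
We define sets of integers $J_1,\dots,J_n$ as follows.
\begin{enumerate}
\item If $m=1$, then $J_1=\emptyset$, and for $k\ge2$ the set $J_k$ consists
of all $j$ with
\[
a_k\le j\le N+(k-2)(n-k).
\]
\item If $m=2$, then $J_k$ consists of all $j$ with
\[
a_k\le j\le N+2(k-1)(n-k),
\]
except those with $j>N+2(k-2)(n-k)$ and $j\not\equiv N \pmod 2$.
\end{enumerate}
Set $J_{n+1}=\{0\}$ and $R_k=\rho_k(J_k)$. Note that $R_{n+1}=\{n\}$.

\begin{thm}\label{thm-roots}
The set of roots of $b(-s)$ is $R_1\cup\dots\cup R_{n+1}$.
\end{thm}

\begin{thm}\label{thm-mult}
Every root of $b(-s)$ has multiplicity at most two. A root is simple unless it
is an integer which lies in at least two of the sets $R_k$.
\end{thm}

For $\mathfrak{sl}_n$ one replaces $b(s)$ by $b(s-1)$ (see \cite[2.5]{BMS}).
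For example we have
\begin{align*}
\mathfrak{gl}_3:\quad
b(s)&=(s+3)(s+\tfrac{10}3)(s+\tfrac{11}3)(s+4)(s+5),\\
\mathfrak{sp}_4:\quad
b(s)&=(s+2)(s+\tfrac94)(s+\tfrac52)(s+\tfrac{11}4)(s+3)(s+5),\\
\mathfrak{gl}_4:\quad
b(s)&=(s+4)(s+\tfrac{17}2)\prod_{i=17}^{22}(s+\tfrac i4)
      \prod_{i=15}^{20}(s+\tfrac i3).
\end{align*}
In the last case $-5$ is a double root (Proposition \ref{prop-gl4}), so the
bound in Theorem \ref{thm-mult} is attained. In general we do not decide
whether an integer lying in several $R_k$ is a simple or a double root. Types
$D$, $E$, $F$, $G$ are not treated.

By taking radial parts we realize $b(s)$ as the minimal polynomial of an
endomorphism of a holonomic module over a Weyl algebra. Radial parts were used
for the $b$-function of a related hypersurface by Walters \cite{Walters}. The
eigenvalues of our endomorphism are detected by $n+1$ Euler characteristics.
We compute these from the varieties of spanning line configurations of
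Pawlowski and Rhoades \cite{PR} and their analogues for $m=2$.

\section{$b$-Functions of Ideals}

We recall the definition from \cite[2.4]{BMS}. Let $X$ be a smooth affine
variety with ring of differential operators $D(X)$, and let $f_1,\dots,f_r$ be
non-zero generators of an ideal of $\C[X]$. Let $D$ be the Weyl algebra with
generators $y_j$ and $t_j=\partial/\partial y_j$ $(1\le j\le r)$. We define a
grading $\ell$ on $D$ by $\ell(t_j)=1$ and $\ell(y_j)=-1$, and denote by
$V^\ell D$ the sum of the components of degree at least $\ell$. Set
\[
g=\sum_j y_jf_j,\qquad \theta_j=y_jt_j,\qquad s=\sum_j\theta_j .
\]
Then $D(X)\otimes D$ acts on $\C[X][y]e^g$. This is the direct image of
$\C[X]$ under the graph embedding, written with $y_j=-\partial/\partial t_j$.

\begin{defn}
The $b$-function of the ideal is the monic polynomial $b(s)$ of least degree
such that $b(s)e^g\in D(X)\,V^1D\,e^g$.
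\end{defn}

It exists and does not depend on the generators or on their number
(\cite[2.1, 2.5]{BMS}).

\section{Radial Parts}

Let $\h=\C^n$ be the diagonal Cartan subalgebra of $\g$ with standard basis
$e_1,\dots,e_n$, and let $W$ be the Weyl group. Set
$S=\C[\h]=\C[x_1,\dots,x_n]$, and identify $\C[\g]^G$ with $S^W$. We set
\[
f_j=\frac1{mj}\sum_{i=1}^n x_i^{mj}\quad(j\ge1),\qquad
I=(f_1,\dots,f_n)\subset S .
\]
We have $f_j\in I^2$ for $j>n$. From now on $r=n+1$; the redundant generator
$f_{n+1}$ is included on purpose. We set $I^a=S$ for $a\le0$.

Let $s_\alpha$ be the reflection in a root $\alpha$, and let $\mathsf H$ be the
rational Cherednik algebra generated by $S$, $W$ and the Dunkl operators
\[
T_i=\partial_i+\sum_{\alpha>0}\frac{\alpha(e_i)}{\alpha}(1-s_\alpha).
\]
The $T_i$ commute, $\mathsf H=\C[T]\otimes S\otimes\C W$, and
$[T_i,f]=\partial_if$ for $f\in S^W$. Since the parameter of $\mathsf H$ is an
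integer, we have the following (the roles of $x$ and $T$ can be exchanged by
an automorphism of $\mathsf H$).

\begin{lem}[Berest--Etingof--Ginzburg {\cite[\S\S1, 2]{BEG}}]\label{lem-O}
Every $\mathsf H$-module on which $f_1,\dots,f_n$ act locally nilpotently is a
direct sum of simple modules $\C[T]\otimes\tau$, where $\tau$ is an
irreducible $W$-module killed by the $x_i$.
\end{lem}

Let $\mathbf e\in\C W$ be the averaging idempotent. The next lemma is known
(see \cite{Wallach}, \cite{LS}, \cite[\S4]{BEG}), and we include a short proof.

\begin{lem}\label{lem-radial}
The algebras $D(\g)^G$ and $\mathbf e\mathsf H\mathbf e$ have the same image
in $\operatorname{End}(S^W)$.
\end{lem}

\begin{proof}
Let $\Delta$ be the product of the positive roots. The Laplacian of $\g$ and
$\sum T_i^2$ both act on $S^W$ by
$\Omega=\Delta^{-1}(\sum\partial_i^2)\Delta$. Hence both images contain $S^W$
and $\Omega$. Both consist of differential operators whose principal symbols
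lie in $\C[\h\times\h^*]^W$. For $D(\g)^G$ this follows from Harish-Chandra's
theorem \cite{HC} that radial parts lie in $\Delta^{-1}D(\h)^W\Delta$. By
Weyl's theorem $\C[\h\times\h^*]^W$ is generated by the sums
$\sum_ix_i^a\eta_i^b$ with $m\mid a+b$. Such a sum is a multiple of the symbol
of $(\operatorname{ad}\Omega)^bf_{(a+b)/m}$. By induction on the order, both
images are generated by $S^W$ and $\Omega$.
\end{proof}

The algebra $\mathsf H\otimes D$ acts on $\mathcal B=S[y]e^g$. We set
\[
P^\ell=V^\ell D\cdot Se^g=\sum_b y^bI^{\ell+|b|}e^g,\qquad
\mathcal G=\mathcal B\Big/\sum_iT_i\mathcal B,
\]
and denote the image of $P^\ell$ in $\mathcal G$ by $U^\ell$.

\begin{prop}\label{prop-reduction}
$b(s)$ is the minimal polynomial of $s$ on $U^0/U^1$. In particular
$\mathfrak{so}_{2n+1}$ and $\mathfrak{sp}_{2n}$ have the same $b$-function.
\end{prop}

\begin{proof}
Set $F^\ell=\mathsf H\,V^\ell D\,e^g=\C[T]P^\ell$. We average over $G$ and
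over $W$ and use Lemma \ref{lem-radial}. For a polynomial $\beta$ this shows
that $\beta(s)e^g\in D(\g)V^1D\,e^g$ if and only if $\beta(s)e^g\in F^1$. The
operator $s$ commutes with $\mathsf H$, and it commutes with $V^0D$ modulo
$V^1D$. Hence $b(s)$ is its minimal polynomial on $F^0/F^1$.

Since $f_jP^\ell\subset P^{\ell+1}$, Lemma \ref{lem-O} applies to
$\mathcal B/F^\ell$, which is therefore free over $\C[T]$. So
$F^\ell/\sum T_iF^\ell$ embeds in $\mathcal G$, with image $U^\ell$. Thus
$U^0/U^1$ is the space of $T$-coinvariants of $F^0/F^1$. By Lemma \ref{lem-O}
the image of a non-zero endomorphism of $F^0/F^1$ is a direct summand with
non-zero coinvariants. The assertion follows.
\end{proof}

We consider the graded $D$-module
\[
M=\bigoplus_{\ell\in\Z}U^\ell/U^{\ell+1},
\]
on which $W$ acts by $D$-automorphisms. It is generated by the classes
$\bar\phi\in U^0/U^1$ of $\phi e^g$ $(\phi\in S)$, and $\bar\phi$ depends only
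on $\phi$ modulo $I$. The operator $\sigma=s+\ell$ is a $D$-endomorphism of
$M$, and its minimal polynomial is $b(s)$. There is a second grading $\deg$ on
$M$, given by $\deg x_i=1$, $\deg y_j=-mj$ and $\deg e^g=0$.

For an irreducible $W$-module $\tau$ let $c_\tau$ be the scalar by which
$\sum_{\alpha>0}s_\alpha$ acts on it. Set $M_\tau=\Hom_W(\tau,M)$, and let
$M_{\tau,\rho}$ be the generalized eigenspace of $\sigma$ in $M_\tau$ with
eigenvalue $-\rho$. For $p\ge0$ we define
\[
L_p=\sum_iT_ix_i^{mp+1},\qquad \xi_p=\sum_{j=1}^{r-p}(j+p)\,y_jt_{j+p}.
\]

\begin{lem}\label{lem-xi}
We have $t_r\bar\phi=0$ and $m\xi_p\bar\phi=-\overline{L_p\phi}$ for
$\phi\in S$. On $M_\tau$ we have
\begin{equation}\label{eq-euler}
m\xi_0=-(\deg{}+n+N+c_\tau).
\end{equation}
\end{lem}

\begin{proof}
For $\phi\in S[y]$ the element
\[
L_p(\phi e^g)=\Big(L_p\phi+m\sum_{j=1}^r(j+p)y_jf_{j+p}\phi\Big)e^g
\]
vanishes in $\mathcal G$. The first two assertions follow since $f_j\in I^2$
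for $j>n$. The last one follows from the case $p=0$ and the identity
$L_0=\sum x_i\partial_i+n+N+\sum_{\alpha>0}s_\alpha$.
\end{proof}

\section{Composition Factors}

\begin{lem}\label{lem-factors}
The $D$-module $M$ has finite length. Each composition factor has the form
\begin{equation}\label{eq-simple}
\C[t_1,\dots,t_{k-1}]\otimes L'\otimes\C[y_{k+1},\dots,y_r]\qquad(1\le k\le r),
\end{equation}
where $y_1,\dots,y_{k-1}$ and $t_{k+1},\dots,t_r$ kill $1\otimes L'\otimes1$,
and $L'$ is $\C[y_k]$ or $y_k^\gamma\C[y_k^{\pm1}]$ with $\gamma\notin\Z$.
\end{lem}

\begin{proof}
Let $M^{(i)}$ be the span of the elements $y^bt^a\bar\phi$ with
$|a|+|b|\le i$. It is finite dimensional, and it is stable under every $\xi_p$
by Lemma \ref{lem-xi}. Hence the symbols of the $\xi_p$ vanish on the
characteristic variety of $M$. At a point where $y_k$ is the first non-zero
$y$-coordinate, their vanishing gives successively $t_r=\dots=t_k=0$. So the
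characteristic variety has dimension at most $r$, and $M$ is holonomic.

Let $L$ be a composition factor. Since $t_r$ is locally nilpotent on $L$, the
operator $y_r$ is not. Let $k$ be the least index such that $y_k$ is not
locally nilpotent on $L$. Then $y_k$ is injective, because $L$ is simple. The
common kernel of $y_1,\dots,y_{k-1}$ is non-zero, and for $p\ge1$ the operator
$\xi_p$ acts on it by $\sum_{j\ge k}(j+p)y_jt_{j+p}$. These $\xi_p$ raise
$\deg$ and preserve each $M^{(i)}$, so they all kill some non-zero vector $v$
of this kernel. Taking $p=r-k,\dots,1$ we get $t_rv=\dots=t_{k+1}v=0$.

By Kashiwara's lemma $L$ has the form \eqref{eq-simple} with a simple
$\C\langle y_k,t_k\rangle$-module $L'$. Since $\xi_0$ is locally finite,
$\theta_k$ has an eigenvector in $L'$. As $y_k$ is injective, $L'$ is one of
the two modules listed.
\end{proof}

We call $k$ the \emph{index} of the module \eqref{eq-simple}. By Lemma
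\ref{lem-factors} each $\theta_j$ is locally finite on $M$. Let $M_a$
$(a\in\C^r)$ be the joint generalized eigenspaces, and let $\nu_j$ be the
nilpotent part of $\theta_j$. Each $\nu_j$ is a $D$-endomorphism. The nilpotent
part of $\sigma$ is $\nu=\sum\nu_j$, and \eqref{eq-euler} gives
\begin{equation}\label{eq-nu}
\sum_j j\,\nu_j=0 .
\end{equation}
A weight $a$ of a factor of index $k$ satisfies $a_j\in\Z_{<0}$ for $j<k$ and
$a_j\in\Z_{\ge0}$ for $j>k$. If the factor occurs in $M_{\tau,\rho}$, then
$\sum a_j\equiv-\rho \pmod\Z$. Hence $L'=\C[y_k]$ if and only if $\rho\in\Z$.

\begin{lem}\label{lem-nilp}
We have $\nu^2=0$. Moreover $\nu=0$ on $M_{\tau,\rho}$ if $\rho\notin\Z$, or if
all composition factors of $M_{\tau,\rho}$ have index $k$ or $k+1$ for some
$k$.
\end{lem}

\begin{proof}
We work inside $M_{\tau,\rho}$. Let $a$ be a weight with $a_j\in\Z$. If
$a_j=d\ge0$, then on $M_a$ the operator
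$y_j^{d+1}t_j^{d+1}=\theta_j(\theta_j-1)\cdots(\theta_j-d)$ is $\nu_j$ times an
invertible operator. If $a_j=-d<0$, the same is true of
$t_j^dy_j^d=(\theta_j+1)\cdots(\theta_j+d)$. Thus $\nu_j|_{M_a}$ factors
through a weight space $M_{a'}$, where $a'$ differs from $a$ only in the $j$-th
coordinate and exactly one of $a_j,a'_j$ is negative.

Suppose $\rho\notin\Z$. Then $a$ has exactly one non-integral coordinate $a_k$,
and $k$ determines which of the other coordinates are negative. So $\nu_j=0$ on
$M_a$ for $j\ne k$, and $\nu_k=0$ by \eqref{eq-nu}. The same argument applies
if $\rho\in\Z$ and only the indices $k,k+1$ occur.

Suppose $\rho\in\Z$ and $i<j$. If $\nu_i\nu_j\ne0$, then applying the
factorization twice we find a weight with $a_i\ge0>a_j$. There is no such
weight, so $\nu_i\nu_j=0$. Multiplying \eqref{eq-nu} by $\nu_j$ we get
$\nu_j^2=0$. Hence $\nu^2=0$.
\end{proof}

For $1\le k\le r$ let $\Kos_k$ denote the Koszul complex with respect to the
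commuting operators
\[
t_1,\dots,t_{k-1},\quad y_k-1,\quad y_{k+1},\dots,y_r .
\]
On a simple module \eqref{eq-simple} of index $k'$ it has finite dimensional
homology. Its Euler characteristic is $0$ if $k'>k$, and $1$ if $k'=k$. If
$k'<k$, it is $(-1)^{k-k'}$ when $L'=\C[y_{k'}]$, and $0$ otherwise. Let
$\varepsilon_k(\tau,\rho)$ be the Euler characteristic of
$\Kos_k(M_{\tau,\rho})$, and set $\varepsilon_0=0$. Then the number of
composition factors of index $k$ in $M_{\tau,\rho}$ is
\begin{equation}\label{eq-count}
\varepsilon_k(\tau,\rho)\quad(\rho\notin\Z),\qquad
\varepsilon_k(\tau,\rho)+\varepsilon_{k-1}(\tau,\rho)\quad(\rho\in\Z).
\end{equation}

The complex $\Kos_k(M_\tau)$ is graded by $w=\deg{}-mk\ell$. Here
$w(y_j)=m(k-j)=-w(t_j)$, and each Koszul generator has the degree of its
operator. We set
\[
\chi_k^\tau(q)=\sum_{i,w}(-1)^i\dim H_i(\Kos_k(M_\tau))_w\,q^w .
\]

\begin{prop}\label{prop-detect}
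If $\rho=\rho_k(j)$ with $j\in\Z$, then $\varepsilon_k(\tau,\rho)$ is the
coefficient of $q^j$ in $q^{c_\tau}\chi_k^\tau(q)$. For all other $\rho$ it is
zero.
\end{prop}

\begin{proof}
By \eqref{eq-euler} we have on $M_\tau$
\[
m\sum_j(k-j)\theta_j=mk\sigma+w+n+N+c_\tau .
\]
Let $o_j\in\{0,1\}$ count the $j$-th Koszul generator. For $j<k$ the operator
$\theta_j+1-o_j$ is null-homotopic, a homotopy being given by $y_j$. For $j>k$
the operator $\theta_j+o_j$ is null-homotopic, a homotopy being given by $t_j$.
We add these operators with coefficients $m(k-j)$. It follows that
\[
mk\sigma+w+n+N+c_\tau+m\binom k2=0
\]
on the homology of degree $w$. That is, $\sigma=-\rho_k(w+c_\tau)$ there.
\end{proof}

\section{Spanning Configurations}

We fix $0\le K\le n$ and set $k=K+1$. Let
$Q(\zeta)=\zeta^K+u_K\zeta^{K-1}+\dots+u_1$, and define
\[
\mathcal C=S[u_1,\dots,u_K]\big/\big(x_i^{m-1}Q(x_i^m)\ \big|\ 1\le i\le n\big).
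\]
We grade it by $w(x_i)=1$ and $w(u_j)=m(k-j)$. We regard $\mathcal C$ as a
graded module over $\Lambda_0=\C[t_1,\dots,t_K]$, where $t_j$ has degree $mj$
and acts by $f_j$. We write $\ch$ for the graded character of a $W$-module.
All Gaussian binomial coefficients have base $q^m$, and
$\qb ab=0$ unless $0\le b\le a$.

Let $F$ be a minimal free resolution of a graded module over a polynomial ring.
Keeping only those terms of the differential which are linear in the variables,
we get a complex $\lin F$. Following Herzog and Iyengar \cite{HI} we call the
module \emph{Koszul} if $H_i(\lin F)=0$ for $i>0$. Our modules need not be
finitely generated, but they are bounded below and finite dimensional in each
degree.

Set $E=\C^K$. For $\Sigma\subset\{1,\dots,n\}$ let $Y_\Sigma$ be the variety of
$n$-tuples of lines $(l_1,\dots,l_n)$ in $E\oplus\C$ such that $l_i\subset E$
for $i\in\Sigma$. If $m=1$ we set $Y=Y_{\{1,\dots,n\}}$. If $m=2$ we let $Y$ be
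the disjoint union of all $Y_\Sigma$. By the projective bundle formula
\[
\mathcal C=H^*_{GL(E)}(Y).
\]
Here $x_i^m=c_1(l_i)$, the roots of $Q$ are the Chern roots of $E$, and
$H^{2a}$ has degree $ma$. For $m=2$ the summand $H^*_{GL(E)}(Y_\Sigma)$ is
multiplied by $\prod_{i\in\Sigma}x_i$. We use the resulting shift of degree and
action of the sign changes also for subvarieties of $Y_\Sigma$.

Let $\pi:\bigoplus l_i\to E$ be the natural map, and let $Y^j\subset Y$ be the
locus where $\pi$ has rank $j$. We denote by $Z_j$ the variety $Y^j$ in the
case $K=j$. For $m=1$ this is the variety $X_{n,j}$ of \cite{PR}. Set
\[
A_j=H^*_{GL_j}(Z_j),\qquad B_j=A_j/(f_1,\dots,f_j)A_j .
\]

\begin{lem}\label{lem-free}
$A_j$ is a free $\C[f_1,\dots,f_j]$-module of finite rank, and
$f_iA_j\subset(f_1,\dots,f_j)A_j$ for all $i$.
\end{lem}

\begin{proof}
Here $K=j$. Decompose $Z_j$ according to the dimensions of
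$\pi(l_1\oplus\dots\oplus l_i)$ for $1\le i\le n$. Each piece is a tower of
projective bundles and of complements of projective subbundles, so it has no
odd cohomology with compact support. Since $Z_j$ is smooth, it has no odd
cohomology (for $m=1$ see also \cite{PR}). Hence $A_j$ is free of finite rank
over $\C[u_1,\dots,u_j]$. So it is zero or Cohen--Macaulay of dimension $j$.

In $A_j$ we have $x_i^mQ(x_i^m)=0$. Since $\pi$ is surjective, $Q(\zeta)$
divides $\prod_i(\zeta-x_i^m)$. Consider a point of the support of $A_j$ where
$f_1=\dots=f_j=0$. There the non-zero $x_i^m$ take at most $j$ distinct values.
By the Vandermonde determinant all $x_i^m$ vanish, and then $Q=\zeta^j$. Thus
$f_1,\dots,f_j$ is a system of parameters, which proves the first assertion.
The second one follows inductively from the relations
$\sum_ix_i^{ma}Q(x_i^m)=0$ $(a\ge1)$.
\end{proof}

\begin{prop}\label{prop-koszul}
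The $\Lambda_0$-module $\mathcal C$ is Koszul, and we have
\begin{align}
\ch\big(\mathcal C/(u)\mathcal C\big)
&=\sum_{j=0}^Kq^{m(n-j)(K-j)}\qb Kj\ch B_j,\label{eq-strat}\\
\sum_i(-1)^iq^{-mki}\ch\Tor_i^{\Lambda_0}(\mathcal C,\C)
&=\sum_{j=0}^K(-1)^{K-j}q^{m\sum_{l=j+1}^K(n-l)}\ch B_j.\label{eq-tor}
\end{align}
\end{prop}

\begin{proof}
We first resolve $A_j$ over $\Lambda_0$. Take the Koszul complex of the
sequence $t_i-f_i$ $(j<i\le K)$ on $A_j[t_{j+1},\dots,t_K]$. By Lemma
\ref{lem-free} this is a minimal free resolution. Its linear part is the Koszul
complex of commuting operators $t_i-f_i'$ on $B_j[t_1,\dots,t_K]$, where the
$f_i'$ involve only $t_1,\dots,t_j$. These operators form a regular sequence.
Hence $A_j$ is Koszul and
\begin{equation}\label{eq-torA}
\Tor^{\Lambda_0}(A_j,\C)=B_j\otimes{\textstyle\bigwedge}(\eta_{j+1},\dots,\eta_K),
\qquad w(\eta_i)=mi .
\end{equation}

Now we use the argument of Atiyah and Bott \cite{AB}. The variety $Y_\Sigma$ is
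the quotient by $(\C^\times)^n$ of an open subset of
$\Hom(\C^n,E)\times\C^{n-|\Sigma|}$. So $Y^j$ is smooth, with normal bundle
$\Hom(\ker\pi,\operatorname{coker}\pi)$ of rank $(n-j)(K-j)$. It fibres over the
Grassmannian of $j$-planes in $E$ with fibre $Z_j$. Therefore
\[
\mathcal C_j:=H^*_{GL(E)}(Y^j)=A_j\otimes H^*(BGL_{K-j}),
\]
and $\Lambda_0$ acts on the first factor. The Euler class of the normal bundle
is $1\otimes c_{K-j}^{\,n-j}$ plus terms of lower degree in the second factor.
So it acts injectively on $\mathcal C_j$, and also on
\[
\Tor^{\Lambda_0}(\mathcal C_j,\C)=\Tor^{\Lambda_0}(A_j,\C)\otimes H^*(BGL_{K-j}).
\]

Let $\mathcal C_{\ge j}$ be the equivariant cohomology of the open set
$\bigcup_{i\ge j}Y^i$. The Gysin map $\mathcal C_j\to\mathcal C_{\ge j}$
followed by restriction to $Y^j$ is multiplication by the Euler class. Hence we
have exact sequences of $\Lambda_0$-modules
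\[
0\to\mathcal C_j\to\mathcal C_{\ge j}\to\mathcal C_{\ge j+1}\to0,
\]
in which the first map has degree $m(n-j)(K-j)$ and is injective on $\Tor$.
Thus the resolution of $\mathcal C_{\ge j}$ given by the horseshoe lemma is
minimal, and the three linear parts form a short exact sequence. By descending
induction $\mathcal C=\mathcal C_{\ge0}$ is Koszul.

Set $(q^m)_a=\prod_{i=1}^a(1-q^{mi})$. Since $\mathcal C$ is free over $\C[u]$
and $\ch\mathcal C_j=\ch B_j/(q^m)_j(q^m)_{K-j}$, the exact sequences give
\eqref{eq-strat}. By \eqref{eq-torA} the contribution of $\mathcal C_j$ to the
left side of \eqref{eq-tor} is
\[
q^{m(n-j)(K-j)}\ch B_j\prod_{i=1}^{K-j}\frac{1-q^{-mi}}{1-q^{mi}} ,
\]
which is the $j$-th term of the right side.
\end{proof}

\section{Euler Characteristics}

We keep the notation $k=K+1$.

\begin{prop}\label{prop-chi}
$\chi_k^\tau$ is the multiplicity of $\tau$ in the character \eqref{eq-tor}.
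\end{prop}

\begin{proof}
All constructions below commute with $W$. The Koszul complex of
$y_k-1,y_{k+1},\dots,y_r$ has no higher homology on the modules
\eqref{eq-simple}, hence none on $M$. So $\Kos_k(M)$ has the same homology as
the Koszul complex of $t_1,\dots,t_K$ on
\[
M'=M/(y_k-1,y_{k+1},\dots,y_r)M .
\]

Consider the Rees module
$\mathcal R=\bigoplus_\ell U^\ell z^{-\ell}\subset\mathcal G[z^{\pm1}]$, graded
by $w=\deg$ on $\mathcal G$ and $w(z)=mk$. The operators $u_j=zy_j$ and $t_j/z$
act on it, and they induce $y_j$ and $t_j$ on $\mathcal R/z\mathcal R=M$. Set
\[
\mathcal L=\mathcal R/(u_k-1,u_{k+1},\dots,u_r)\mathcal R .
\]
By the vanishing above, $z$ is injective on $\mathcal L$, and
$\mathcal L/z\mathcal L=M'$. Hence the homology of $\Kos_k(M)$ is
$\Tor^{\Lambda'}(\mathcal L,\C)$, where $\Lambda'=\C[z,t_1/z,\dots,t_K/z]$.

Write $u=(u_1,\dots,u_K)$. From the definition of $\mathcal G$ we have
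$\mathcal L[z^{-1}]=\mathcal H[z^{-1}]$, where
\[
\mathcal H=S[u,z]\Big/\sum_i\nabla_iS[u,z],\qquad
\nabla_i=zT_i+x_i^{m-1}Q(x_i^m).
\]
The $\nabla_i$ commute, and modulo $z$ their Koszul complex has no higher
homology. So $z$ is injective on $\mathcal H$, and
$\mathcal H/z\mathcal H=\mathcal C$. The ring $\Lambda=\C[z,t_1,\dots,t_K]$
acts on $\mathcal H$ by $t_j=z\,\partial/\partial u_j+f_j$, and this lifts the
action of $\Lambda_0$ on $\mathcal C$.

We claim that $\mathcal L=\Lambda'\mathcal H$. Let $\mathcal L_a$ be the image
in $\mathcal H[z^{-1}]$ of $\Psi_a=\sum_{i\le a}z^{-i}I^i[u,z]$. By the formula
for $P^\ell$ we have $\mathcal L=\bigcup_a\mathcal L_a$ and
$\mathcal L_0=\mathcal H$. It suffices to show that for $\psi\in\Psi_a$ and
$j\ge1$ the class of $z^{-1}f_j\psi$ lies in $\Lambda'\mathcal L_a$. For
$j\le K$ we have $z^{-1}f_j\psi=(t_j/z)\psi-\partial\psi/\partial u_j$. For
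$j=k+p$ with $p\ge0$ we use induction on $j$ and the relation
\[
0\equiv z^{-1}\sum_i\nabla_i(x_i^{mp+1}\psi)
=L_p\psi+mz^{-1}\Big((k+p)f_{k+p}\psi+\sum_{l=1}^K(l+p)f_{l+p}u_l\psi\Big).
\]
Here $L_p\psi\in\Psi_a$, because $[L_p,f_l]=m(l+p)f_{l+p}$. This proves the
claim.

Let $F$ be the minimal free resolution of $\mathcal H$ over $\Lambda$. Then
$F/zF$ is the minimal free resolution of $\mathcal C$ over $\Lambda_0$, so
$F_i=\Lambda\otimes\Tor_i^{\Lambda_0}(\mathcal C,\C)$. By Proposition
\ref{prop-koszul} the complex $\lin F/z\lin F$ has no higher homology. By the
graded Nakayama lemma the same is true of $\lin F$.

Let $\mathfrak n=(z,t_1,\dots,t_K)\subset\Lambda$, with $\mathfrak n^a=\Lambda$
for $a\le0$. We filter $F$ by the subcomplexes with terms
$\mathfrak n^{a-i}F_i$. The filtration is finite in each degree $w$, and the
associated graded complex is $\lin F$. Therefore the $a$-th subcomplex is a
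resolution of $\mathfrak n^a\mathcal H$. We multiply it by $z^{-a}$ and take
the union over $a$. Since
\[
\bigcup_az^{-a}\mathfrak n^{a-i}=z^{-i}\Lambda',\qquad
\bigcup_az^{-a}\mathfrak n^a\mathcal H=\Lambda'\mathcal H=\mathcal L,
\]
we obtain a free resolution of $\mathcal L$ over $\Lambda'$ with terms
$z^{-i}\Lambda'\otimes\Tor_i^{\Lambda_0}(\mathcal C,\C)$. Thus
$\Tor^{\Lambda'}(\mathcal L,\C)$ is the homology of a bounded complex with
terms $z^{-i}\Tor_i^{\Lambda_0}(\mathcal C,\C)$. These are finite dimensional
in each degree, and the assertion follows.
\end{proof}

We label the irreducible $W$-modules by partitions $\lambda$ of $n$ if $m=1$,
and by pairs $(\lambda,\mu)$ of total size $n$ if $m=2$. The trivial module is
$(n)$ or $((n),\emptyset)$. For any $K\ge0$ let $\Phi_K^\tau$ be the graded
multiplicity of $\tau$ in $(\C[x]/(x^{m(K+1)-1}))^{\otimes n}$. For $K\le n$
this module is $\mathcal C/(u)\mathcal C$. In terms of Schur functions,
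\[
\Phi_K^\tau=
\begin{cases}
s_\lambda(1,q,\dots,q^{K-1})&(m=1),\\
s_\lambda(1,q^2,\dots,q^{2K})\,s_\mu(q,q^3,\dots,q^{2K-1})&(m=2).
\end{cases}
\]

\begin{lem}[cf.\ {\cite[7.19.12]{Stanley}}]\label{lem-tableaux}
There exist $h_0^\tau,\dots,h_n^\tau\in\Z_{\ge0}[q]$ such that
\[
\Phi_K^\tau=\sum_dh_d^\tau\qb{n+K-d}{n}\qquad(K\ge0).
\]
We have $h_0^\tau=0$ unless $m=2$ and $\tau$ is trivial. We have $h_n^\tau=0$
unless $\tau$ is the sign module, in which case $h_n^\tau=q^N$.
\end{lem}

\begin{proof}
$\Phi_K^\tau$ counts the semistandard fillings of $\tau$ with entries in
$\{0,\dots,m(K+1)-2\}$ according to their sum. For $m=2$ the entries are even
in $\lambda$ and odd in $\mu$. By standardization a filling is a pair
consisting of a standard tableau $T$ and a sequence
$0\le a_1\le\dots\le a_n$. The sequence obeys the parity conditions, and
$a_i<a_{i+1}$ if $i+1$ lies in a lower row than $i$ in the same diagram.

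For fixed $T$ there is a least such sequence $a^T$. All of them have the form
$a^T+mb$ with integers $0\le b_1\le\dots\le b_n$. Let $d(T)$ be the least
$K\ge0$ with $a_n^T\le m(K+1)-2$. The bound on the entries then reads
$b_n\le K-d(T)$. So we can take $h_d^\tau=\sum_{d(T)=d}q^{|a^T|}$. Finally,
$d(T)=0$ means that $m=2$ and $a^T=0$. We have $a_n^T\le mn-1$, so $d(T)\le n$,
and equality holds only for $a^T=(m-1,2m-1,\dots,nm-1)$.
\end{proof}

\begin{thm}\label{thm-chi}
We have $\chi_{n+1}^\tau=h_n^\tau$, and for $1\le k\le n$
\[
\chi_k^\tau=\sum_{d<k}h_d^\tau\qb{n-d-1}{n-k}.
\]
\end{thm}

\begin{proof}
Let $B_j^\tau$ be the graded multiplicity of $\tau$ in $B_j$. The equations
\eqref{eq-strat} for $0\le K\le n$ form a unitriangular system. By Lemma
\ref{lem-tableaux} and the $q$-Vandermonde identity
\[
\qb{n+K-d}{n}=\sum_jq^{m(n-j)(K-j)}\qb Kj\qb{n-d}{n-j},
\]
its solution is $B_j^\tau=\sum_dh_d^\tau\qb{n-d}{n-j}$. (For $m=1$ this is the
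character formula of Haglund, Rhoades and Shimozono \cite{HRS} for generalized
coinvariant algebras. For $m=2$ compare Chan and Rhoades \cite{CR}.) By
Proposition \ref{prop-chi} we have
\[
\chi_k^\tau=B_{k-1}^\tau-q^{m(n-k+1)}\chi_{k-1}^\tau,\qquad\chi_0^\tau=0 .
\]
The assertion follows by induction from the $q$-Pascal rule.
\end{proof}

\section{Roots and Multiplicities}

Set $h^\tau=\sum_dh_d^\tau$. Letting $K\to\infty$ in Lemma \ref{lem-tableaux},
we see that $h^\tau$ is the graded multiplicity of $\tau$ in $S/I$. Set
$n(\lambda)=\sum(i-1)\lambda_i$, and let $\lambda'$ be the transpose of
$\lambda$. The scalar $c_\tau$ is $n(\lambda')-n(\lambda)$ for $m=1$, and
\[
2\big(n(\lambda')-n(\lambda)+n(\mu')-n(\mu)\big)+|\lambda|-|\mu|
\]
for $m=2$. So the hook formula for $s_\lambda(1,q,q^2,\dots)$ gives
$q^{c_\tau}h^\tau=h^{\tau\otimes\mathrm{sgn}}$. The highest exponent of this
polynomial is $N$ if $\tau$ is trivial, and less than $N$ otherwise. Its lowest
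exponent is
\[
\beta(\tau)=\sum_i\binom{\lambda_i}2\quad(m=1),\qquad
\beta(\tau)=\sum_i\lambda_i^2+\sum_i\mu_i(\mu_i-1)\quad(m=2).
\]

\begin{prop}\label{prop-support}
For $1\le k\le n+1$ the exponents which occur in $q^{c_\tau}\chi_k^\tau$ for
some $\tau$ are exactly the elements of $J_k$.
\end{prop}

\begin{proof}
For $k=n+1$ this is clear, since $c_{\mathrm{sgn}}=-N$. Let $k\le n$. There is
no cancellation in the formula of Theorem \ref{thm-chi}, and the exponents of
$\qb{n-d-1}{n-k}$ are $0,m,\dots,m(n-k)(k-1-d)$.

Let $d(\tau)$ be the least $K$ with $\Phi_K^\tau\ne0$. Then $\chi_k^\tau\ne0$
if and only if $d(\tau)<k$, and in this case we call $\tau$ admissible. For
$m=1$ this means that $\lambda$ has at most $k-1$ rows. For $m=2$ it means that
$\lambda$ has at most $k$ rows and $\mu$ has at most $k-1$ rows. If $k=1$, only
the trivial module for $m=2$ is admissible, and the assertion holds. So let
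$k\ge2$.

The trivial module has $h_{2-m}^\tau=1$ and no other term. All other terms have
$d\ge1$ and contribute exponents at most $N-1+m(n-k)(k-2)$. Hence the upper
bounds and the parity condition in the definition of $J_k$ are satisfied.

For the lower bound, assign the cost $mc-1$ to a box in column $c$ of
$\lambda$, and the cost $2c-2$ to a box in column $c$ of $\mu$. Then
$\beta(\tau)$ is the total cost of $\tau$. The costs of the boxes available to
admissible shapes are, in increasing order, $\lfloor(mi-1)/(mk-1)\rfloor$ for
$i\ge1$. So the minimum of $\beta(\tau)$ over admissible $\tau$ is $a_k$. For
$m=2$ the value $a_k+1$ is also attained: remove a most expensive corner from a
minimizer, and start a new column in the other diagram.

It remains to show that there are no further gaps. We have
$h^\tau_{d(\tau)}=\Phi^\tau_{d(\tau)}$. For a partition $\kappa$ with at most
$a$ rows, $s_\kappa(1,q,\dots,q^{a-1})$ is, up to a power of $q$, the character
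of a representation of $\mathfrak{sl}_2$ whose weights have the same parity.
Hence its exponents form an interval of length
$\sum_{i<l\le a}(\kappa_i-\kappa_l)$. So the exponents of
$\Phi^\tau_{d(\tau)}$ form a progression of difference $m$. Let $\delta(\tau)$
be its number of steps. For admissible $\tau$ the polynomial
$q^{c_\tau}\chi_k^\tau$ contains the exponents
\begin{equation}\label{eq-prog}
\beta(\tau)+mi,\qquad0\le i\le\delta(\tau)+(n-k)(k-1-d(\tau)).
\end{equation}
We pass from $\tau$ to another admissible $\tau^*$ by one of two moves.
\begin{enumerate}
\item If a diagram $\kappa$ of $\tau$ has $l\ge2$ rows, move a box from row $l$
to row $1$. Then $\beta(\tau^*)-\beta(\tau)=m(\kappa_1-\kappa_l+1)$, and
$\kappa_1-\kappa_l\le\delta(\tau)$.
\item If $m=2$ and $\tau=((a),(b))$ with $a\ge0$ and $b\ge2$, take
$\tau^*=((a+1,1),(b-2))$. Then $\beta(\tau^*)-\beta(\tau)=2a+8-4b$, and
$\delta(\tau)=a$.
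\end{enumerate}
In both cases $\beta(\tau^*)\equiv\beta(\tau)\pmod m$ and
$\beta(\tau^*)\le\beta(\tau)+m(\delta(\tau)+1)$. So no gap arises between the
progressions \eqref{eq-prog} for $\tau$ and $\tau^*$. After finitely many moves
we reach the trivial module or, for $m=2$, the module $((n-1),(1))$. For the
trivial module \eqref{eq-prog} ends at $N+m(n-k)(k-3+m)$. For $((n-1),(1))$ it
ends at $N-1+2(n-k)(k-2)$. Starting from $\beta(\tau)=a_k$, and for $m=2$ also
from $\beta(\tau)=a_k+1$, we obtain every element of $J_k$.
\end{proof}

Let us prove Theorems \ref{thm-roots} and \ref{thm-mult}. By Proposition
\ref{prop-reduction} a number $\rho$ is a root of $b(-s)$ if and only if
$M_{\tau,\rho}\ne0$ for some $\tau$. By \eqref{eq-count} this holds if and only
if $\varepsilon_k(\tau,\rho)\ne0$ for some $k$ and $\tau$. By Propositions
\ref{prop-detect} and \ref{prop-support} we have $\varepsilon_k(\tau,\rho)\ne0$
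for some $\tau$ exactly when $\rho\in R_k$. This proves Theorem
\ref{thm-roots}.

By Lemma \ref{lem-nilp} every root is at most double, and the non-integral
roots are simple. Suppose that an integer $\rho$ lies in only one set $R_k$. By
\eqref{eq-count} the composition factors of each $M_{\tau,\rho}$ have index $k$
or $k+1$. So $\rho$ is simple by Lemma \ref{lem-nilp}. This proves Theorem
\ref{thm-mult}.

\begin{prop}\label{prop-gl4}
For $\g=\mathfrak{gl}_4$ the root $-5$ of $b(s)$ is double.
\end{prop}

\begin{proof}
Take $\tau=(2,2)$. Then $c_\tau=0$, $\chi_3^\tau=q^2$,
$\chi_4^\tau=q^2+q^4$, and the other $\chi_k^\tau$ vanish. By \eqref{eq-count}
the composition factors of $M_{\tau,5}$ have indices $3,4,4,5$.

The module $\tau$ occurs in $S/I$ once in degree $2$ and once in degree $4$.
The first copy contains $\phi=x_1x_2+x_3x_4$. We have
\[
L_2\phi=\sum_i\partial_i(x_i^3\phi)
+\sum_{i<l}(x_i^2+x_ix_l+x_l^2)(\phi+s_{il}\phi).
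\]
Modulo $I$ the two sums are $-\phi^2$ and $3\phi^2$, and
$\phi^2\equiv2x_1^2x_2^2\notin I$. By Lemma \ref{lem-xi} the $D$-module
$M_\tau$ is therefore generated by one element $v$, with
\[
\xi_0v=-12v,\qquad\xi_1v=0,\qquad t_5v=0 .
\]

Consider a homomorphism from $M_{\tau,5}$ to the module \eqref{eq-simple} of
index $k$ with $L'=\C[y_k]$. The image of the component of $v$ has eigenvalue
$-5$ for $s$ and $-12$ for $\xi_0$. So it is a combination of monomials
$t^ay^b$ with $b_5=0$ and
\[
|a|-|b|=6-k,\qquad
\sum_{j<k}(k-j)a_j+\sum_{j>k}(j-k)b_j=5k-12-\binom k2 .
\]
For $k=3$ there is no such monomial. For $k=5$ there is only $t_2$, which is
not killed by $\xi_1$. For $k=4$ there is only $t_3^2$. Hence $M_{\tau,5}$ has
a unique maximal submodule, and the quotient has index $4$.

It follows that $M_{\tau,5}$ is generated by a vector of weight
$(-1,-1,-1,0,0)$. This weight space has dimension two, and the elements of $D$
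of weight zero are the polynomials in the $\theta_j$. So some $\nu_j$ is
non-zero. By the proof of Lemma \ref{lem-nilp} only $\nu_3$ and $\nu_4$ can be
non-zero. By \eqref{eq-nu} we have $3\nu_3+4\nu_4=0$, and hence
$\nu=\nu_3/4\ne0$.
\end{proof}

\end{document}
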